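\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{On Lehmer's problem for free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

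\begin{abstract}
Let $A$ be a square matrix over the integral group ring of a free group,
with Fuglede-Kadison determinant positive and less than $1.0001$. We show
that $A$ is stably equivalent to a block triangular matrix, each of whose
diagonal blocks is defined over a cyclic subgroup. Consequently L\"uck's
version of Lehmer's problem for free groups is equivalent to Lehmer's
original problem. We also classify the matrices of determinant one, which
extends Kronecker's theorem to free groups.
\end{abstract}

\maketitle

\section*{Introduction}

Lehmer \cite{Le} asked in 1933 whether Mahler measures of integer
polynomials can be arbitrarily close to $1$ without being equal to $1$.
The polynomials of measure $1$ are described by Kronecker's theorem.
Breusch \cite{Br} and Smyth \cite{Sm} found a gap above $1$ for
non-reciprocal polynomials. Boyd \cite{Bo} and Lawton \cite{La} extended
Kronecker's theorem to several commuting variables, and reduced Lehmer's
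problem in that setting to the case of one variable. The Mahler measure is
the Fuglede-Kadison determinant of a free abelian group, so both questions
make sense for any group $G$. L\"uck \cite{Lu3} asked for which $G$ the
determinants of matrices over $\Z G$ have a gap above $1$. For a
non-abelian free group, Ben Aribi \cite{BA} showed that $1+x+y$ has
determinant $2/\sqrt3=1.1547\ldots$, which is below Lehmer's record
$1.1762\ldots$. As far as we know, no gap has been established for these
groups, even on the assumption that there is one for $\Z$. Matrices of
determinant $1$ were characterised by Kerr and Li \cite{KL} and by Hayes
\cite{Ha2}, in answer to a question of Deninger, under the hypothesis that
they have a bounded inverse. That hypothesis excludes the cyclotomic
polynomials.

Here we determine the structure of all integer matrices over a free group
$F$ with determinant in $(0,1.0001)$. By Theorem \ref{main}, they are
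assembled from one-variable matrices evaluated at elements of $F$. So
there is an unconditional gap for all other matrices, uniform in the size
of the matrix and in the rank of $F$. It follows that L\"uck's problem has
the same answer for $F$ as for $\Z$, and that Kronecker's theorem holds
for $F$. We make no progress on the case of $\Z$ itself, and we do not
expect the constant $1.0001$ to be optimal.

Our starting point is the argument by which L\"uck \cite{Lu1} and Mathai
and Rothenberg \cite{MR} proved the homotopy invariance of $L^2$ torsion.
There one compares a Fuglede-Kadison determinant with determinants of
finite integer matrices, which cannot be less than $1$, and concludes that
an invertible matrix has determinant exactly $1$. We use such a comparison
for the converse problem. Finite quotients and F\o lner sets are replaced
by finitely many Euclidean lattices, whose metrics come from Green
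functions on a tree. When the determinant is near $1$, integer maps
between these lattices still obey the lower bound, up to a small error.
Certain commutators would violate it, so they vanish, and this forces the
matrix to come from a cyclic subgroup. The construction of the metrics is
related to the formula of Mai and Speicher \cite{MS}, which expresses the
determinant of a matrix of semicircular elements through Gurvits' capacity.
We also rely on the slope theory of lattices \cite{St}, \cite{Gr},
\cite{Bos}.

\section{Preliminaries}

\subsection{Determinants and Lehmer constants}

A general reference for this subsection is \cite[Chapter 3]{Lu2}.
A matrix $A\in M_n(\mathbb CG)$ acts on $\ell^2(G)^n$. Let $\Tr$ be the von
Neumann trace, with $\Tr(I_n)=n$. We use the Fuglede-Kadison determinant
\cite{FK} in the form
$$
\Det A=\lim_{t\to0^+}\exp\left(\tfrac12\Tr\log(t^2+A^*A)\right),
$$
so that $\Det A=0$ if $A$ is not injective. It is multiplicative, and the
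determinant of a block triangular matrix is the product of the determinants
of its diagonal blocks. It does not change if $G$ is replaced by a larger
group. Restricting scalars to a subgroup of index $k$ raises it to the
power $k$. For $G=\Z$ it is the Mahler measure of the Laurent polynomial
$\det A$.

\begin{theorem}[\cite{Lu1}, {\cite[Chapter 13]{Lu2}}]\label{det}
Let $G$ be residually finite. If $A\in M_n(\Z G)$ is injective on
$\ell^2(G)^n$, then $\Det A\ge1$.
\end{theorem}

Square matrices $A,B$ over $\Z G$ are \emph{stably equivalent} if
$P(A\oplus I_k)Q=B\oplus I_l$ for some $k,l$ and some matrices $P,Q$ which
are invertible over $\Z G$. They then have isomorphic cokernels. If $G$ is
residually finite they also have the same determinant, because Theorem
\ref{det} applies to $P^{\pm1}$ and $Q^{\pm1}$.

The \emph{Lehmer constant} of $G$ is
$$
\Lambda(G)=\inf\{\Det A:\ n\ge1,\ A\in M_n(\Z G),\ \Det A>1\}.
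$$
It is written $\Lambda^w(G)$ in \cite{Lu3}. Thus $\Lambda(\Z)$ is the
infimum of the Mahler measures greater than $1$ of integer polynomials in
one variable.

\subsection{Slopes of Euclidean lattices}

A \emph{lattice} is a free abelian group $L$ of finite rank. It is
\emph{Euclidean} if $L\otimes\R$ has a scalar product, and then $\deg L$
is minus the logarithm of its covolume. Sublattices and torsion free
quotients carry the induced metrics. One has $\deg L=\deg L'+\deg L/L'$
whenever $L/L'$ is torsion free.

\begin{theorem}[Canonical filtration \cite{St}, \cite{Gr}]
A Euclidean lattice $L$ of rank $r$ has $r$ real \emph{slopes}, counted
with multiplicity, with the following properties.
\begin{itemize}
\item[(1)] Their sum is $\deg L$. The slopes of an orthogonal sum are those
of the summands.
\item[(2)] A sublattice $L'$ has degree at most $\mu_{\max}(L)\rk L'$, and a
torsion free quotient $L''$ has degree at least $\mu_{\min}(L)\rk L''$,
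where $\mu_{\max}$ and $\mu_{\min}$ are the extreme slopes.
\item[(3)] For each $\mu\in\R$ there is a sublattice $L^{\ge\mu}$ whose
slopes are the slopes of $L$ that are at least $\mu$. The quotient
$L/L^{\ge\mu}$ is torsion free and has the remaining slopes.
\end{itemize}
\end{theorem}

Let $\det'\varphi$ denote the product of the non-zero singular values of a
linear map $\varphi$. A homomorphism $\varphi:L\to L'$ of Euclidean lattices
satisfies $\deg\varphi(L)=\deg(L/\ker\varphi)-\log\det'\varphi$. By (2),
this gives the slope inequality (cf.\ \cite{Bos})
\begin{equation}\label{slope}
\log{\det}'\varphi\ \ge\ \rk\varphi\cdot
\big(\mu_{\min}(L)-\mu_{\max}(L')\big).
\end{equation}
For standard lattices this is the bound $\det'\varphi\ge1$ for integer
matrices. Applying \eqref{slope} to the induced map
$L^{\ge\mu}\to L'/L'^{\ge\mu}$, we obtain
\begin{equation}\label{funct}
\|\varphi\|\le1\quad\Longrightarrow\quad
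\varphi(L^{\ge\mu})\subset L'^{\ge\mu}\ \text{ for all }\mu.
\end{equation}

\subsection{Idempotents and commutators}

For a linear map $\varphi$ between Euclidean spaces, put
$$
\ell(\varphi)=\log\max_{k\ge0}\|{\wedge^k\varphi}\|.
$$
This is the sum of the logarithms of the singular values greater than $1$.
It is subadditive under composition, additive under orthogonal sums, and
does not increase under restriction to a subspace.

Let $p$ be an idempotent on a Euclidean space $E$. Write $p=\hat p+a$,
where $\hat p$ is the orthogonal projection onto $pE$. Then
$a=\hat pa(1-\hat p)$ and $pp^*=\hat p+aa^*$, so
\begin{equation}\label{ellp}
\ell(p)=\log{\det}'p=\tfrac12\log\det(1+aa^*).
\end{equation}
Let $E^p$ be the space $E$ with the metric which is unchanged on $pE$ and on
$(1-p)E$, and which makes these two subspaces orthogonal. The map
$E/\ker p\to pE$ multiplies volumes by $e^{\ell(p)}$. Hence so does the
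identity map $E\to E^p$. We write $\ell^p$ for $\ell$ computed in $E^p$.

\begin{lemma}\label{pinch}
If $p,q$ are commuting idempotents, then $|\ell^q(p)-\ell(p)|\le\ell(q)$.
\end{lemma}

\begin{proof}
Both $(E^p)^q$ and $(E^q)^p$ are the orthogonal sum of the four joint
eigenspaces. Comparing volumes gives $\ell(p)+\ell^p(q)=\ell(q)+\ell^q(p)$.
Moreover $\ell^p(q)=\ell(q|_{pE})+\ell(q|_{(1-p)E})$ lies between $0$ and
$2\ell(q)$.
\end{proof}

\begin{lemma}\label{comm}
If $p,q$ are idempotents and $[p,q]=pq-qp$ has rank $\rho$, then
$$
\log{\det}'[p,q]\le-\rho\log\tfrac43+8\big(\ell(p)+\ell(q)\big).
$$
\end{lemma}

\begin{proof}
Write $p=\hat p+a$ and $q=\hat q+b$ as above, and put $P=p-\frac12$,
$Q=q-\frac12$. Then $[p,q]$ is the product of the row $R=(P,Q)$ and the
column $C=(Q,-P)^{\top}$. We have $(\hat p-\frac12)^2=\frac14$, and
$(x+y)(x+y)^*\le\frac32xx^*+3yy^*$ for all $x,y$. Therefore
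$RR^*\le\frac34(1+4aa^*+4bb^*)$. By \eqref{ellp},
$$
\|{\wedge^\rho R}\|^2\le(\tfrac34)^\rho\det(1+4aa^*)\det(1+4bb^*)
\le(\tfrac34)^\rho e^{8\ell(p)+8\ell(q)}.
$$
The same bound holds for $C$, and
$\det'[p,q]\le\|{\wedge^\rho R}\|\,\|{\wedge^\rho C}\|$.
\end{proof}

\begin{lemma}\label{random}
Let $C(x,y)$ be a rational matrix depending bilinearly on $x,y\in\Q^d$, and
let $R$ be its maximal rank. If $x,y$ are independent and uniformly
distributed in $\{0,1\}^d$, then $\E\rk C(x,y)\ge R/4$.
\end{lemma}

\begin{proof}
By the Schwartz-Zippel lemma with multiplicities \cite{DKSS}, a non-zero
polynomial of degree $R$ over any field has average order of vanishing at
most $R/2$ on $\{0,1\}^d$. The determinant of a polynomial matrix vanishes
to order at least $k$ wherever the matrix has corank $k$. So a matrix of
linear forms of generic rank $R$ has average rank at least $R/2$ on
$\{0,1\}^d$. Apply this first to the variables $x$, over the field $\Q(y)$,
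and then to the variables $y$.
\end{proof}

\section{Matrices of small determinant}

In this section $F$ is a free group. We are concerned with the following
case of the problem posed in \cite{Lu3}.

\begin{problem}[Lehmer's problem for free groups]
Is $\Lambda(F)>1$?
\end{problem}

A positive answer requires $\Lambda(\Z)>1$, since $F$ contains $\Z$. The
next definition describes the matrices which are accounted for by cyclic
subgroups.

\begin{definition}
A square matrix $A$ over $\Z F$ is of \emph{cyclic type} if it is stably
equivalent to a block triangular matrix whose diagonal blocks are identity
matrices or have the form $I-w_iM_i$, where $1\ne w_i\in F$ and
$M_i\in GL_{d_i}(\Z)$.
\end{definition}

In that case $\Det A$ is the Mahler measure of the integer polynomial
$\prod_i\det(I-zM_i)$.

Any matrix involves finitely many generators, and for $F=\Z$ we may adjoin a
generator and afterwards set it equal to the given one. We return to this
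in the proof of Theorem \ref{main}, and assume until then that $F$ has
finite rank at least $2$. Write $F=\pi_1(\Gamma)$, where $\Gamma$ is a
finite connected trivalent graph without loops; multiple edges are allowed.
A half-edge $h$ of $\Gamma$ has a vertex $v(h)$, an edge $e(h)$, and an
opposite half-edge $\bar h$ with $e(\bar h)=e(h)$.

\begin{definition}
A \emph{system} of size $N$ consists of lattices $U_v$ and $V_e$, indexed by
the vertices and edges of $\Gamma$, with $\sum\rk U_v=\sum\rk V_e=N$,
together with homomorphisms $\pi_h:U_{v(h)}\to V_{e(h)}$. Lift these data to
the universal cover $\widetilde\Gamma$. Then the formula
$$
(\delta u)_{e(h)}=\pi_hu_{v(h)}+\pi_{\bar h}u_{v(\bar h)}
$$
defines a map of free $\Z F$-modules. We regard it as a matrix
$\delta\in M_N(\Z F)$, by choosing bases of the lattices and lifts of the
cells.

A \emph{subsystem} is a family of subspaces $U'_v\subset U_v\otimes\Q$ and
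$V'_e\subset V_e\otimes\Q$ with $\pi_hU'_{v(h)}\subset V'_{e(h)}$. Its
\emph{index} is $\sum\dim V'_e-\sum\dim U'_v$. A system of positive size is
\emph{simple} if every non-zero proper subsystem has index at least $1$.
\end{definition}

Simplicity is King's notion of stability \cite{Ki} for these quiver
representations.

\begin{proposition}\label{linear}
Every $A\in M_n(\Z F)$ with $\Det A>0$ is stably equivalent to a block
triangular matrix whose diagonal blocks are the matrices $\delta_i$ of
simple systems, and $1\le\Det\delta_i\le\Det A$.
\end{proposition}

\begin{proof}
Fix an edge $e_0$ of $\widetilde\Gamma$ with an endpoint $v_0$. Let $A$ send
the $j$th basis vector to $\sum_{i,g}a_{jig}\,gy_i$. Place the generator
$gy_i$ on the edge $ge_0$. For each $j$ choose a finite subtree $R_j$
containing every $gv_0$ for which some $a_{jig}$ is non-zero. Place one new
generator on each vertex and each edge of $R_j$. Map a vertex generator to
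its coboundary in $R_j$, adding $\sum_ia_{jig}\,gy_i$ if the vertex is
$gv_0$. Taking all translates under $F$ produces a system. The sum of the
vertex generators of $R_j$ is mapped to $\sum a_{jig}\,gy_i$. Modulo the
$gy_i$, all but one of the vertex generators of $R_j$ are mapped to a basis
of the span of its edge generators. So $\delta$ is stably equivalent to $A$.

Since $\delta$ is injective on $\ell^2$, every subsystem has non-negative
index, by a count of von Neumann dimensions. Choose a maximal chain of
subsystems of index $0$, and intersect it with the lattices. The successive
quotients are simple systems, and $\delta$ is block triangular in adapted
bases. The product of the $\Det\delta_i$ is $\Det A>0$, and each factor is
at least $1$ by Theorem \ref{det}.
\end{proof}

We now pass from the operator $\delta$ to finitely many Euclidean lattices.

\begin{definition}
A choice of Euclidean metrics on all the $U_v$ and $V_e$ is
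\emph{contracting} if $\|\pi_h\|\le1$ for every $h$. Its \emph{defect} is
$\eps=\sum_e\deg V_e-\sum_v\deg U_v$.
\end{definition}

\begin{proposition}\label{metric}
For every system and every $t>0$ there are contracting metrics of defect at
most $\frac12\log\Det(t^2+\delta^*\delta)$.
\end{proposition}

\begin{proof}
Adjoints and determinants refer to the chosen bases. Consider
$$
H=\begin{pmatrix}t&\delta^*\\-\delta&t\end{pmatrix}.
$$
This is an operator on the tree whose nodes are the vertices and edges of
$\widetilde\Gamma$, and whose links are the half-edges. It is $t$ plus a
skew-adjoint operator, and it remains so when links are deleted. Hence it is
invertible, and the diagonal blocks of the inverse are real positive
definite matrices of norm at most $1/t$, depending smoothly on $t$. Delete
one lift of the link $h$, and let $X_h$ and $Y_h$ be the diagonal blocks of
the resulting inverse at the vertex and at the edge of that link. Put
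$$
P_v=t+\sum_{v(h)=v}\pi_h^*Y_h\pi_h,\qquad
P_e=t+\sum_{e(h)=e}\pi_hX_h\pi_h^*.
$$
Removing a node disconnects its neighbours from each other. So the Schur
complement formula shows that the diagonal blocks of $H^{-1}$ are
$P_v^{-1}$ and $P_e^{-1}$, and that
\begin{equation}\label{cavity}
X_h^{-1}=P_{v(h)}-\pi_h^*Y_h\pi_h,\qquad
Y_h^{-1}=P_{e(h)}-\pi_hX_h\pi_h^*=t+\pi_{\bar h}X_{\bar h}\pi_{\bar h}^*.
\end{equation}

We claim the following Bethe formula (cf.\ \cite{BBGSS} for Jacobi matrices
on trees):
\begin{equation}\label{bethe}
\begin{split}
\log\Det(t^2+\delta^*\delta)={}&\sum_v\log\det P_v+\sum_e\log\det P_e\\
&-\sum_h\log\det(1+Y_h\pi_hX_h\pi_h^*).
\end{split}
\end{equation}
View the right side as a function of independent variables $t,X_h,Y_h$. Its
gradient with respect to $Y_h$ is
$$
\pi_hP_{v(h)}^{-1}\pi_h^*-\pi_hX_h\pi_h^*(1+Y_h\pi_hX_h\pi_h^*)^{-1},
$$
which vanishes by the first equation in \eqref{cavity}. In the same way the
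gradient with respect to $X_h$ vanishes by the second. So the total
derivative of the right side in $t$ is
$$
\sum_v\tr P_v^{-1}+\sum_e\tr P_e^{-1}=\Tr H^{-1}
=2t\Tr(t^2+\delta^*\delta)^{-1},
$$
which is the derivative of the left side. Both sides are $2N\log t+o(1)$ as
$t\to\infty$, and \eqref{bethe} follows.

Let $h,\bar h$ be the half-edges of $e$. By \eqref{cavity} we have
$1+Y_h\pi_hX_h\pi_h^*=Y_hP_e$ and $P_e=Y_h^{-1}+Y_{\bar h}^{-1}-t$. Hence
the three terms of \eqref{bethe} belonging to $e,h,\bar h$ add up to
$$
-\log\det(Y_hP_eY_{\bar h})\ \ge\ -\log\det(Y_h+Y_{\bar h}).
$$
Give $U_v$ the Gram matrix $P_v$, and $V_e$ the Gram matrix
$Y_h+Y_{\bar h}$. The bound on the defect follows. Finally,
$$
\pi_h^*Y_{\bar h}\pi_h=\pi_h^*(t+\pi_hX_h\pi_h^*)^{-1}\pi_h\le X_h^{-1}.
$$
So $\pi_h^*(Y_h+Y_{\bar h})\pi_h\le P_{v(h)}$ by \eqref{cavity}, and the
metrics are contracting.
\end{proof}

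\emph{From here until Theorem \ref{main}, we fix a simple system of size
$N\ge2$ with contracting metrics of defect $\eps<10^{-4}$.} Let $\mu_-$ and
$\mu_+$ be the least and the greatest slope of all the lattices $U_v,V_e$.
Put $K_h=\ker\pi_h$, with the metric induced from $U_{v(h)}$.

\begin{proposition}\label{split}
One has $\mu_+-\mu_-\le\eps$. If $i,j,l$ are the half-edges at a vertex
$v$, then $U_v=K_i\oplus K_j\oplus K_l$ as a group, and $\pi_i$ maps
$K_j\oplus K_l$ isomorphically onto $V_{e(i)}$. Moreover
\begin{equation}\label{loss}
\sum_e\deg V_e-\sum_h\deg K_h\le3\eps.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{funct}, the lattices $U_v^{\ge\mu}$ and $V_e^{\ge\mu}$ span a
subsystem. The integral of its index over $\mu\in\R$ is $\eps$, because
the degree is the sum of the slopes. The index is zero for $\mu\le\mu_-$ and
for $\mu>\mu_+$. In between, the subsystem is non-zero and proper, so its
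index is at least $1$. This proves the first assertion.

If $0\ne u\in K_i\cap K_j$, then $u$ and $\pi_lu$ span a non-zero proper
subsystem of index at most $0$. So $K_i\cap K_j=0$. Suppose that the image
of $\pi_h$ lies in a hyperplane of $V_{e(h)}\otimes\Q$. Take this hyperplane
at $e(h)$, its preimage at $v(\bar h)$, and the whole space elsewhere. This
is again a non-zero proper subsystem of index at most $0$. So every $\pi_h$
has finite cokernel. Since $\pi_h$ is a contraction,
\begin{equation}\label{quot}
\deg V_{e(h)}\ge\deg U_{v(h)}-\deg K_h+\log|\coker\pi_h|.
\end{equation}

Let $s_v$ be the addition map from the orthogonal sum of $K_i,K_j,K_l$ to
$U_v$. Let $Z_v$ be its kernel, of rank $k_v$, and let $C_v$ be its cokernel
modulo torsion, of rank $k_v'$. Put
$\theta_v=\deg U_v-\sum_{v(h)=v}\deg K_h$. Summing \eqref{quot} over all
half-edges gives
\begin{equation}\label{theta}
\sum_v\theta_v+\sum_h\log|\coker\pi_h|\le2\eps.
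\end{equation}
Summing the equations $\rk V_{e(h)}=\rk U_{v(h)}-\rk K_h$ gives
$\sum k_v'=\sum k_v$. Also
$$
\theta_v\ge\deg C_v-\deg Z_v-\log{\det}'s_v.
$$
We estimate the three terms. First, $\deg C_v\ge k_v'\mu_-$. Secondly,
$Z_v$ projects injectively to each of $K_i,K_j,K_l$, since these meet
pairwise in $0$. So its Gram matrix is a sum of three matrices, each of
determinant at least $e^{-2k_v\mu_+}$. Minkowski's determinant inequality
gives $\deg Z_v\le k_v(\mu_+-\frac12\log3)$. Thirdly, if the domain of
$s_v$ has rank $D$, then $s_v^*s_v$ has trace $D$ and rank $D-k_v$. The
inequality $\log x\le x-1$ gives $\log\det's_v\le k_v/2$. Altogether,
$$
2\eps\ \ge\ \Big(\frac{\log3-1}{2}-\eps\Big)\sum_vk_v.
$$
Since $(\log3-1)/2>0.04$, all the $k_v$ and $k_v'$ vanish. Now
$\det's_v\le1$, so
$$
\theta_v=\log|\coker s_v|-\log{\det}'s_v\ge\log|\coker s_v|\ge0.
$$
As $2\eps<\log2$, it follows from \eqref{theta} that all the $s_v$ and
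$\pi_h$ are onto. The left side of \eqref{loss} is $\eps+\sum\theta_v$,
which is at most $3\eps$.
\end{proof}

By Proposition \ref{split}, a vector which arrives at a vertex splits into
a part that turns left and a part that turns right. We record this by two
operators. Choose a cyclic order of the half-edges at each vertex. A
\emph{turn} is an ordered pair $(i,j)$ of distinct half-edges at one vertex.
It has \emph{type} $1$ if $j$ follows $i$, and type $0$ otherwise. Put
$K_{(i,j)}=K_l$, where $l$ is the third half-edge, and form the orthogonal
sums
$$
\K=\bigoplus_{(i,j)}K_{(i,j)},\qquad \V=\bigoplus_hV_{e(h)}.
$$
Let $D_h$ be the projection of $\V$ onto the summand $h$. Define
$\alpha,\beta:\K\to\V$ as follows. The map $\alpha$ sends $u\in K_{(i,j)}$
to $\pi_iu$ in the summand $i$, and $\beta$ sends it to $-\pi_ju$ in the
summand $\bar\jmath$. Both are isomorphisms of groups. Let $\Omega$ be the
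orthogonal projection of $\K$ onto the turns of type $1$, and put
$$
\sigma=\beta\alpha^{-1},\qquad \Pi_0=\alpha\Omega\alpha^{-1},\qquad
\Pi_j=\sigma^{-j}\Pi_0\sigma^j\quad(j\in\Z).
$$
The $\Pi_j$ are idempotent endomorphisms of the lattice $\V$, and
$\Pi_{-1}=\beta\Omega\beta^{-1}$. We write $\Pi_j^{(1)}=\Pi_j$ and
$\Pi_j^{(0)}=1-\Pi_j$.

\begin{proposition}\label{line}
Suppose that the $\Pi_j$, $j\in\Z$, have a common eigenvector in
$\V\otimes\Q$ or in its dual. Then they all commute, and $\delta$ is stably
equivalent to $I-wM$ for some $1\ne w\in F$ and $M\in GL_d(\Z)$.
\end{proposition}

\begin{proof}
Let $\iota$ exchange the summands $h$ and $\bar h$ of $\V$. Then
$\iota\sigma\iota=\sigma^{-1}$. If $(h,j)$ is the turn of type $\omega$
starting at $h$, write $\omega\cdot h=\bar\jmath$. For each $\omega$ this
defines a permutation of the half-edges. The idempotents $D_h$,
$\sigma^{-1}D_{h'}\sigma$ and $\Pi_0$ correspond under $\alpha$ to
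coordinate projections of $\K$. So they commute, and
\begin{equation}\label{turn}
\Pi_0^{(\omega)}D_h=\Pi_0^{(\omega)}\sigma^{-1}D_{\omega\cdot h}\sigma
=D_h\sigma^{-1}D_{\omega\cdot h}\sigma.
\end{equation}

Suppose that $W\subset\V\otimes\Q$ is invariant under $\sigma$, $\iota$ and
the $D_h$. Then $W=\bigoplus_hV'_{e(h)}$ for certain subspaces $V'_e$, and
$W$ is invariant under $\Pi_0$ by \eqref{turn}. Hence
$\alpha^{-1}W=\beta^{-1}W$ is a sum of subspaces of the
$K_{(i,j)}\otimes\Q$, and the same subspace $K_l'$ occurs for $(i,j)$ and
for $(j,i)$. The spaces $U_v'=K'_i\oplus K'_j\oplus K'_l$ and
$V'_{e(i)}=\pi_i(K'_j\oplus K'_l)$ form a subsystem of index $0$. Therefore
$W$ is zero or the whole space. Taking annihilators, the same holds in the
dual.

Call $x$ \emph{pure} if each $\sigma^jx$, $j\in\Z$, lies in a single summand.
If $x$ is a common eigenvector of the $\Pi_j$, then so is each $\sigma^jx$.
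If $\Pi_0x=\omega x$, then \eqref{turn} gives
$\sigma D_hx=D_{\omega\cdot h}\sigma x$. By induction in both directions,
each $D_hx$ is pure. The span of the pure vectors is invariant under
$\sigma$, $\iota$ and the $D_h$, so it is the whole space. Thus all the
idempotents $\sigma^{-j}D_h\sigma^j$ commute. If the eigenvector is in the
dual, the transposed argument gives the same conclusion. By \eqref{turn},
the $\Pi_j$ commute.

These idempotents decompose the lattice as $\V=\bigoplus_c\V_c$, where $c$
runs over finitely many bi-infinite edge paths in $\Gamma$ without
backtracking, and $\V_c\ne0$. The map $\sigma$ shifts $c$, and $\iota$
reverses it. So each $c$ is periodic, and by the second paragraph there is
only one up to shift and reversal. No path without backtracking is a shift
of its own reverse. Let $\gamma$ be the closed path given by one period of
$c$. Then $U_v$ has one summand for each visit of $\gamma$ to $v$, and $V_e$
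has one for each passage of $\gamma$ through $e$. Each vertex summand is
mapped isomorphically onto the two edge summands adjacent to it along
$\gamma$, and is killed by the third map. For suitable bases and lifts,
$\delta$ is therefore a cyclic block matrix, with blocks $I$ on the diagonal,
$-I$ next to the diagonal, and $-wM$ in the corner. Here $w\ne1$ is
represented by $\gamma$ or its reverse, and $M\in GL_d(\Z)$. Elementary
operations reduce this matrix to $(I-wM)\oplus I$.
\end{proof}

It remains to prove that the $\Pi_j$ commute. Suppose that they do not, and
let $n\ge1$ be least with $[\Pi_0,\Pi_n]\ne0$. Then $\Pi_i$ and $\Pi_j$
commute whenever $|i-j|<n$. So the $\Q$-algebras
$$
\mathcal A^-=\Q[\Pi_{-n},\dots,\Pi_{-1}],\qquad
\mathcal A^+=\Q[\Pi_0,\dots,\Pi_{n-1}]
$$
are commutative. There is no bound on $n$ in terms of $\eps$, and the errors
in our estimates grow linearly with $n$. We shall compensate by finding a
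commutator whose rank also grows linearly with $n$.

For $0\le r\le n$ define random idempotents
$$
f_r^+=\sum_{\omega\in\{0,1\}^r}x_\omega\prod_{j=0}^{r-1}\Pi_j^{(\omega_j)},
\qquad
f_r^-=\sum_{\omega\in\{0,1\}^r}y_\omega\prod_{j=0}^{r-1}\Pi_{-1-j}^{(\omega_j)},
$$
where the $x_\omega$ and $y_\omega$ are independent and uniform in $\{0,1\}$.

\begin{proposition}\label{upper}
For $0\le r\le n$ one has $\E\,\ell(f_r^\pm)\le12r\eps$.
\end{proposition}

\begin{proof}
We first show that if an idempotent $g$ on $\K$ commutes with $\Omega$, then
\begin{equation}\label{six}
|\ell(\alpha g\alpha^{-1})-\ell(g)|\le6\eps,\qquad
|\ell(\beta g\beta^{-1})-\ell(g)|\le6\eps.
\end{equation}
Let $\V'=\V^{\Pi_0}$, in the notation of 1.3, so that
$\deg\V-\deg\V'=\ell(\Pi_0)$. By Lemma \ref{pinch}, passing from $\V$ to
$\V'$ changes $\ell(\alpha g\alpha^{-1})$ by at most this amount. The images
under $\alpha$ of the summands of $\K$ are orthogonal in $\V'$. Hence
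$\alpha:\K\to\V'$ is a contraction, and for these metrics $\ell(\alpha)=0$
and $\ell(\alpha^{-1})=\deg\V'-\deg\K$. By subadditivity, the total change
is at most $\deg\V-\deg\K$. This is twice the left side of \eqref{loss},
which proves the first inequality. For the second, use $\Pi_{-1}$ in place
of $\Pi_0$.

Now let $1\le r\le n$. Let $g,g'$ be independent copies of
$\beta^{-1}f_{r-1}^+\beta$. They commute with $\Omega$, since $f_{r-1}^+$
commutes with $\Pi_{-1}$. Separating the terms of $f_r^+$ according to
$\omega_0$ shows that $\alpha^{-1}f_r^+\alpha$ has the same distribution as
$\Omega g+(1-\Omega)g'$. Since $\Omega$ is an orthogonal projection,
$$
\E\,\ell(\alpha^{-1}f_r^+\alpha)
=\E\,\ell(\Omega g)+\E\,\ell((1-\Omega)g')=\E\,\ell(g).
$$
By \eqref{six}, $\E\,\ell(f_r^+)\le\E\,\ell(f_{r-1}^+)+12\eps$, while
$\ell(f_0^+)=0$. Exchanging $\alpha$ and $\beta$ replaces $\Pi_j$ by
$\Pi_{-1-j}$, and gives the result for $f_r^-$.
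\end{proof}

\begin{proposition}\label{lower}
There are $X\in\mathcal A^-$ and $Y\in\mathcal A^+$ with
$\rk[X,Y]\ge n/3$.
\end{proposition}

\begin{proof}
We work over $\Q$. Choose $\gamma_1,\dots,\gamma_{n-1}\in\{0,1\}$ such that
$$
\kappa=[\Pi_0,\Pi_n]\prod_{j=1}^{n-1}\Pi_j^{(\gamma_j)}\ne0,
$$
and put $\kappa_i=\sigma^{-i}\kappa\sigma^i$. For $-n\le i\le-1$ let
$$
X_i=\Pi_i\prod_{i<j<0}\Pi_j^{(\gamma_{j-i})}\in\mathcal A^-,\qquad
Y_i=\Pi_{i+n}\prod_{0\le j<i+n}\Pi_j^{(\gamma_{j-i})}\in\mathcal A^+.
$$
Then $[X_i,Y_i]=\kappa_i$, and $[X_i,Y_{i'}]=0$ for $i'<i$. So the
commutator of $\sum t_is^{-i}X_i$ with $\sum s^iY_i$ tends to
$\sum t_i\kappa_i$ as $s\to0$. Put $r=\lceil n/3\rceil$. It is enough to
show that $\sum_{i=-r}^{-1}t_i\kappa_i$ has rank at least $r$ for generic
$t_i$.

For a word $w=(w_0,\dots,w_{n-r-1})$ in $0$ and $1$, put
$E_w=\prod_j\Pi_j^{(w_j)}$. These idempotents satisfy $E_wE_{w'}=0$ for
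$w\ne w'$. For $-r\le i\le-1$ we have $\kappa_i=E_{w(i)}\kappa_iE_{w(i)}$,
where $w(i)_j=\gamma_{j-i}$. So the ranks belonging to different words add.
Fix a word $w$ which equals $w(i)$ for exactly $q\ge1$ values of $i$. We must
show that a generic combination of these $\kappa_i$ has rank at least $q$.
This is clear for $q=1$, so let $q\ge2$.

The difference of two such values of $i$ is a period of $w$, and is at most
$r-1$. The length $n-r$ of $w$ is at least $2(r-1)$. By the theorem of Fine
and Wilf \cite{FW}, each such difference is a multiple of the least period
$p$ of $w$. Any two of these occurrences of $w$ in $\gamma$ overlap in at
least $p$ letters, so their union has period $p$. Hence the values of $i$
form a progression $i_0,i_0+p,\dots,i_0+(q-1)p$. With $T=\sigma^p$ and
$k=\kappa_{i_0}$, the operators in question are $k_d=T^{-d}kT^d$ for
$0\le d<q$.

Let $B$ be the image of $E_w$, and let $B'$ be the space of functionals
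$\varphi$ with $\varphi E_w=\varphi$. For $a\ge0$ put
$$
B_a=\{v:\ v,Tv,\dots,T^av\in B\},\qquad
B_a'=\{\varphi:\ \varphi,\varphi T^{-1},\dots,\varphi T^{-a}\in B'\},
$$
and put $B_a=B$, $B'_a=B'$ for $a<0$. The intersection of the $B_a$ is
invariant under $T$, and $\Pi_0,\dots,\Pi_{p-1}$ act on it by scalars. Hence
so do all the $\Pi_j$. As the $\Pi_j$ do not commute, this intersection is
zero by Proposition \ref{line}. The same holds for the $B_a'$.

Regard $k$ as an element of $I\otimes J$, where $I$ is its image and $J$ is
the image of its transpose. Let $k_{a,b}$ be the class of $k$ in
$$
\big(I/(I\cap B_{a+1})\big)\otimes\big(J/(J\cap B'_{b+1})\big).
$$
It is zero if $a<0$ or $b<0$, and non-zero when $a$ and $b$ are large. Choose
$a,b$ with $k_{a,b}\ne0$ and $a+b$ minimal. There are a functional $\lambda$
vanishing on $B_{a+1}$ and a vector $x$ annihilated by $B'_{b+1}$ such that
$\lambda kx\ne0$. For $0\le d<q$ we have $T^{-d}I\subset B$ and
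$JT^d\subset B'$, since $k_d=E_wk_dE_w$. Therefore
$$
T^{-d}(I\cap B_{a-d+1})\subset B_{a+1},\qquad
(J\cap B'_{b-d+1})T^d\subset B'_{b+1}.
$$
It follows that, for $0\le d,d'<q$, the number $\lambda T^{-d}kT^{d'}x$ is a
linear function of $k_{a-d,b-d'}$. By minimality it vanishes unless
$d=d'=0$.

Consider the $q\times q$ matrix with entries
$\lambda T^j\big(\sum_dt_dk_d\big)T^{-j'}x$, for $0\le j,j'<q$. Among the
entries with $j,j'\le d$, the variable $t_d$ occurs only at $(d,d)$, where
its coefficient is $\lambda kx$. Expanding successively in
$t_{q-1},\dots,t_0$ shows that the determinant is a non-zero polynomial. So
$\sum t_dk_d$ has generic rank at least $q$.
\end{proof}

Together with the slope inequality, these propositions yield our main
result.

\begin{theorem}\label{main}
Let $F$ be a free group and let $A\in M_m(\Z F)$. If $0<\Det A<1.0001$, then
$A$ is of cyclic type. In particular, $\Det A$ is the Mahler measure of an
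integer polynomial in one variable.
\end{theorem}

\begin{proof}
Suppose first that $F$ has finite rank at least $2$. By Proposition
\ref{linear}, it is enough to treat the matrix $\delta$ of a simple system
with $1\le\Det\delta<1.0001$. If the size is $1$, then $\delta$ is an integer
times a group element, and the integer is $\pm1$. Otherwise Proposition
\ref{metric}, with $t$ small, provides contracting metrics of defect
$\eps<10^{-4}$. If the $\Pi_j$ commute, then they have a common eigenvector,
and Proposition \ref{line} applies.

Suppose that they do not commute, and let $n$ be as above. The commutator
$[f_n^-,f_n^+]$ is an endomorphism of the lattice $\V$; call its rank $\rho$.
The slopes of $\V$ lie in an interval of length $\eps$, by Proposition
\ref{split}. So \eqref{slope} and Lemma \ref{comm} give
$$
-\eps\rho\le\log{\det}'[f_n^-,f_n^+]
\le-\rho\log\tfrac43+8\big(\ell(f_n^-)+\ell(f_n^+)\big).
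$$
By Proposition \ref{lower} and Lemma \ref{random}, $\E\rho\ge n/12$. Taking
expectations and using Proposition \ref{upper}, we find
$$
\frac n{12}\big(\log\tfrac43-\eps\big)\le192\,n\eps.
$$
Thus $\log\frac43\le2305\,\eps<0.24$. This is false, since
$\log\frac43>0.28$.

If $F$ has infinite rank, pass to a free factor of finite rank over which
$A$ is defined. If $F=\langle z\rangle$, apply the result in
$\langle z,y\rangle$ and put $y=z$. A block $I-w_iM_i$ in which $w_i$ becomes
trivial turns into an integer matrix. Its determinant is $\pm1$, since
$0<\Det A<2$, so it can be replaced by an identity block. The case of the
trivial group is clear.
\end{proof}

\section{Applications}

We now draw the consequences of Theorem \ref{main}. Throughout, $F$ is a
non-trivial free group.

\subsection{Lehmer's problem}

\begin{proposition}\label{lehmer}
The determinants of square matrices over $\Z F$ which lie in $[1,1.0001)$
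are exactly the Mahler measures of integer polynomials in one variable which
lie in that interval. Hence
$$
\min\{\Lambda(\Z),1.0001\}\le\Lambda(F)\le\Lambda(\Z).
$$
If a group $G$ contains $F$ with finite index, then $\Lambda(G)>1$ if and
only if $\Lambda(\Z)>1$.
\end{proposition}

\begin{proof}
The first two assertions follow from Theorem \ref{main} and the inclusion
$\Z\subset F$. If $F$ has index $k$ in $G$, then
$\Lambda(F)^{1/k}\le\Lambda(G)\le\Lambda(F)$ by 1.1.
\end{proof}

For example, Lehmer's problem for $SL_2(\Z)$ is equivalent to the classical
one. The next statement gives a test for the unconditional gap. For a square
matrix $A$ over $\Z F$, let $\Delta_A$ be the ordinary determinant of its
image over the abelianisation of $F$. This is a Laurent polynomial in
commuting variables.

\begin{proposition}
Suppose that $\Det A>0$, that $\Delta_A\ne0$, and that some irreducible factor
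of $\Delta_A$ has a Newton polytope of dimension at least $2$. Then
$\Det A\ge1.0001$.
\end{proposition}

\begin{proof}
Otherwise $A$ is of cyclic type. Then $\Delta_A$ is a unit times
$\prod_i\det(I-z_iM_i)$, where the monomial $z_i$ is the image of $w_i$.
Every irreducible factor of this product has a segment or a point as its
Newton polytope.
\end{proof}

\begin{remark}
For the Mahler measure of $\Delta_A$ itself, the lower bound of Amoroso and
David \cite{AD} under this hypothesis depends on the degree.
\end{remark}

Mahler measures of integer polynomials in one variable are algebraic
integers, and $2/\sqrt3$ is not. So Ben Aribi's element $1+x+y$ is not of
cyclic type, and the constant in Theorem \ref{main} cannot be raised beyond
$2/\sqrt3$. We expect this to be the true threshold, but our estimates are
far from proving it.

\begin{conjecture}
Every square matrix $A$ over $\Z F$ with $0<\Det A<2/\sqrt3$ is of cyclic
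type.
\end{conjecture}

\subsection{Kronecker's theorem and entropy}

\begin{proposition}\label{kronecker}
A square matrix $A$ over $\Z F$ has $\Det A=1$ if and only if it is of cyclic
type, with all eigenvalues of the matrices $M_i$ roots of unity.
\end{proposition}

\begin{proof}
Either condition implies that $A$ is of cyclic type, the first by Theorem
\ref{main}. Then $\Det A$ is the Mahler measure of $\prod_i\det(I-zM_i)$, and
Kronecker's theorem applies to this polynomial.
\end{proof}

Let $F$ be countable, and let $X_A$ be the Pontryagin dual of the cokernel of
$A$. It is a compact abelian group on which $F$ acts by automorphisms. Hayes
\cite{Ha1} proved that, for any sofic approximation, the topological entropy
of this action is $\log\Det A$ when $A$ is injective on $\ell^2$, and is
infinite otherwise.

\begin{proposition}
If $X_A$ has entropy less than $\log1.0001$, then it has a finite chain of
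closed invariant subgroups whose successive quotients are coinduced from
actions of infinite cyclic subgroups of $F$ by automorphisms of tori. The
entropy is zero precisely when there is such a chain arising from matrices
$M_i$ as in Proposition \ref{kronecker}. The positive entropies of the
actions $X_A$ are bounded away from zero if and only if $\Lambda(\Z)>1$.
\end{proposition}

\begin{proof}
By Theorem \ref{main}, $A$ is of cyclic type. The diagonal blocks are
injective, so the cokernel of $A$ has a finite filtration whose quotients are
the cokernels of the $I-w_iM_i$. Each of these is induced from a
$\langle w_i\rangle$-module with underlying group $\Z^{d_i}$. Dualising gives
the first assertion. The others restate Propositions \ref{kronecker} and
\ref{lehmer}.
\end{proof}

\end{document}
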